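\documentclass[11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{ques}{Question}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Max}{\operatorname{Max}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\id}{\mathrm{id}}

\title{On the isometries of Hofer's metric and the space of equators}
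\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hofer's metric on the group of Hamiltonian diffeomorphisms of a closed symplectic manifold is preserved by translations, by inversion, and by conjugation with symplectic or anti-symplectic diffeomorphisms. We prove that these maps generate all of its isometries. As a consequence, the metric space alone determines the symplectic manifold, up to the sign of the form. We also prove that every isometry of the space of equators of the two-sphere is induced by an area-preserving homeomorphism, which need not be smooth. The proof combines the local flatness of Hofer's metric with a Baire category argument.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Isometries of Hofer's metric}

Let $(M,\omega)$ be a closed connected symplectic manifold of positive dimension. The group $\Ham(M,\omega)$ carries a bi-invariant metric, discovered by Hofer \cite{Ho} and shown to be non-degenerate in general by Lalonde and McDuff \cite{LM1}. By an \emph{isometry} we mean a bijection that preserves distances. Three kinds of isometries are visible at once: the left and right translations, the inversion $f\mapsto f^{-1}$, and the conjugations by diffeomorphisms that preserve $\omega$ or change its sign.

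Do these generate all isometries?

For normed spaces, the corresponding statement is the Mazur--Ulam theorem \cite{MU}: an isometry that fixes the origin is linear. Lalonde and Polterovich \cite{LP} began the study of isometries of Hofer's metric, and the question of a Mazur--Ulam theorem for $\Ham(M,\omega)$ is raised in \cite[Section 14.4]{Po}. Part of its interest comes from Banyaga's theorem \cite{Ba} that the group $\Ham(M,\omega)$ determines $(M,\omega)$ up to a constant factor. A positive answer means that the distance function can replace the group law. As far as we know, the question was open for every $M$, including the two-sphere. We answer it in general.

\begin{thm}\label{thm:ham}
Let $(M,\omega)$ and $(M',\omega')$ be closed connected symplectic manifolds, and let $\Phi\colon\Ham(M,\omega)\to\Ham(M',\omega')$ be an isometry for the Hofer metrics. Then there exist $h\in\Ham(M',\omega')$, a sign $\epsilon=\pm1$, and a diffeomorphism $a\colon M'\to M$ with $a^*\omega=\pm\omega'$, such that
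\[\Phi(f)=h\circ a^{-1}\circ f^{\epsilon}\circ a\qquad\text{for all } f\in\Ham(M,\omega).\]
\end{thm}

No continuity of $\Phi$ in a $C^k$ topology is assumed. Since every map of this form is an isometry, we obtain the following.

\begin{coro}
The metric spaces $\Ham(M,\omega)$ and $\Ham(M',\omega')$ are isometric if and only if $(M',\omega')$ is symplectomorphic to $(M,\omega)$ or to $(M,-\omega)$.
\end{coro}

\subsection{Lagrangian Hofer distance and the space of equators}

An \emph{equator} is a smooth embedded circle that divides the sphere $S^2$ of area $1$ into two discs of equal area. The set $\cE$ of unoriented equators inherits a metric from $\Ham(S^2)$. Whether it has infinite diameter was a long-standing question. Building on Khanevsky's use of quasimorphisms \cite{Kh}, Serraille and Trifa \cite{ST} showed that either it does, or the link quasimorphisms of \cite{CGHMSS} satisfy certain linear relations. Polterovich and Shelukhin \cite{PS} have since proved that the diameter is infinite.

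With the size of $\cE$ settled, one can ask how much of the sphere its geometry retains. Our method shows that it retains the points, the topology and the measure. In contrast with Theorem \ref{thm:ham}, its symmetries need not respect the smooth structure.

\begin{thm}\label{thm:eq}
Every isometry of $\cE$ has the form $A\mapsto\theta(A)$ for a unique area-preserving homeomorphism $\theta$ of $S^2$, which may reverse orientation. There is an isometry for which $\theta$ is not differentiable.
\end{thm}

Both proofs start from the local flatness of Hofer's metric, found by Bialy and Polterovich \cite{BP} and extended in \cite{LM2,McD}: generating functions identify a smooth neighbourhood of each point with a convex set in a normed space. This does not reduce the problem to the classical Mazur--Ulam theorem, because these neighbourhoods are not open for Hofer's metric. The local version of Theorem \ref{thm:ham} is even false. Every sufficiently small Hamiltonian diffeomorphism of $M\times M$ acts on graphs near the diagonal and preserves the distances between them.

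We proceed in three steps. Baire's theorem gives an open dense set on which an isometry has bounded $C^r$ norm. On this set, we show that the isometry comes from a transformation of the points of $M\times M$. We then propagate this transformation to distant graphs, and find that it must respect the two factors.

The second step follows the pattern of the Banach--Stone theorem, and Lemma \ref{lem:squeeze} adapts an argument from the theory of non-linear isometric embeddings \cite{Fi}. Lemma \ref{lem:geodesic} is a metric version of the principle that Hofer geodesics have fixed extremal points \cite{BP,LM2}.

\subsection{Structure of the paper}

Section \ref{sec:prelim} sets up a common language for the two theorems. In Section \ref{sec:main} we deduce both from three propositions, whose proofs occupy Sections \ref{sec:lin} and \ref{sec:models}. Section \ref{sec:consequences} contains some consequences, and the Annex checks local flatness for equators.

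\section{Preliminaries}\label{sec:prelim}

\subsection{Notations, Hofer distance}

For a continuous function $v$ on a closed manifold, let $\osc v=\max v-\min v$, and let $\Max v$ and $\Min v$ be the sets on which the extrema are attained. All three depend only on $v$ modulo constants. If $\osc(v+w)=\osc v+\osc w$, then maxima add and minima add, so that
\begin{equation}\label{eq:add}
\Max(v+w)=\Max v\cap\Max w,\qquad \Min(v+w)=\Min v\cap\Min w.
\end{equation}

The Hofer norm $\|f\|$ is the infimum of $\int_0^1\osc H_t\,dt$ over the Hamiltonians $H$ with time-one map $f$, and $d(f,g)=\|f^{-1}g\|$. For equators, $d(A,B)=\inf\{\|f\| : f(A)=B\}$, which is a metric by \cite{Ch}.

We treat both spaces as a set $\cL$ of Lagrangian submanifolds of a symplectic manifold $N$, all diffeomorphic to a closed connected manifold $L$.
\begin{itemize}
\item[(H)] $N=(M\times M,(-\omega)\oplus\omega)$, $L=M$, and $\cL$ is the set of graphs of Hamiltonian diffeomorphisms.
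\item[(E)] $N=S^2$, $L=S^1$, and $\cL=\cE$.
\end{itemize}
For $z\in N$ we set $\cL_z=\{A\in\cL : z\in A\}$. An element of $\cL$ that is contained in another is equal to it.

\subsection{Generating functions and local flatness}

Fix a Weinstein neighbourhood of the diagonal, or of a round equator. Transport it to any $A\in\cL$ by a map $\id\times f$ in case (H), or by a Hamiltonian diffeomorphism in case (E). For small $F\in C^\infty(L)/\R$, the graph of $dF$ is then an element $A_F\in\cL$, with $A_0=A$. Norms on $C^\infty(L)/\R$ are computed on representatives of mean zero.

\begin{prop}[Local flatness]\label{prop:flat}
There is $\varepsilon_0>0$ such that
\[d(A_F,A_G)=\osc(F-G)\qquad\text{whenever }\|F\|_{C^3},\|G\|_{C^3}<\varepsilon_0.\]
\end{prop}

In case (H) this is the theorem of Bialy--Polterovich and Lalonde--McDuff, in the form proved for every closed symplectic manifold by McDuff \cite[Proposition 1.8]{McD}. Case (E) is treated in the Annex.

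We call the map $F\mapsto A_F$, on the set $\|F\|_{C^3}<\varepsilon_0$, a \emph{chart} centred at $A$. Unless we mention the Hofer distance, topological terms refer to the topology on $\cL$ defined by the charts and the $C^\infty$ topology on functions. For this topology $d$ is continuous. The space $\cL$ is a Baire space, being locally an open subset of a Fr\'echet space. It is Lindel\"of, being a continuous image of the separable Fr\'echet space of time-dependent Hamiltonians.

Once a chart is fixed, we often write $F$ for $A_F$, and we identify $A_F$ with $L$ by projection. The critical points of $G-F$ are then the points of $A_F\cap A_G$.

\begin{dfn}
A smooth function on $L$ is \textbf{sharp} if it has a unique maximum point and a unique minimum point, both non-degenerate. These are its \textbf{extremal points}.
\end{dfn}

Sharp functions form an open set, on which the extremal points vary continuously. Every point near an extremal point of a sharp function $H$ is the corresponding extremal point of a sharp function near $H$.

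\subsection{Two consequences of invariance}

The first lemma is the displacement argument of Eliashberg and Polterovich \cite{EP}.

\begin{lemma}\label{lem:limit}
If $d(A_n,A)\to0$, then every point of $A$ is a limit of points $z_n\in A_n$.
\end{lemma}

\begin{proof}
Otherwise, after passing to a subsequence, some neighbourhood of a point of $A$ misses every $A_n$.

In case (H), let $A_n$ and $A$ be the graphs of $f_n$ and $f$. Then all the maps $f^{-1}f_n$ displace a fixed ball. Choose non-commuting $g_1,g_2$ supported in this ball. Their commutator is a product of four conjugates of $(f^{-1}f_n)^{\pm1}$, so $0<\|[g_1,g_2]\|\le4d(f,f_n)$, which is absurd.

In case (E), choose a Hamiltonian diffeomorphism $g$ supported in the neighbourhood with $g(A)\neq A$. It fixes $A_n$, so $0<d(A,g(A))\le2d(A,A_n)$, which is absurd.
\end{proof}

In the next lemma, $C$ may be very far from the chart.

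\begin{lemma}\label{lem:geodesic}
Let $A=A_F$ and $B=A_G$ lie in a common chart. Suppose that $G-F$ has a unique maximum point, or a unique minimum point, and let $z\in A\cap B$ be this point. If $C\in\cL$ satisfies
\[d(C,B)=d(C,A)+d(A,B),\]
then $z\in C$.
\end{lemma}

\begin{proof}
We treat the case of a maximum; the other is symmetric. Let $Z\subset B$ be the minimum set of $G-F$, and suppose that $z\notin C$. We construct a function $K$ on $N$ with $K(z)=1$ and $K\le0$ on $Z$, whose Hamiltonian flow acts on $\cL$ by isometries fixing $C$.

In case (E), take a bump function at $z$ that vanishes near $C\cup Z$.

In case (H), let $C$ be the graph of $f$ and write $z=(x_0,u_0)$, so that $f^{-1}(u_0)\ne x_0$. Since $B$ is a graph, $x_0$ is not the first coordinate of a point of $Z$. Choose $k\colon M\to[0,1]$ with $k(x_0)=1$, vanishing at $f^{-1}(u_0)$ and on the first projection of $Z$. Put
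\[K(x,u)=k(x)-k(f^{-1}(u)).\]
The flow of $K$ has the form $\psi_t\times f\psi_tf^{-1}$, with $\psi_t$ a Hamiltonian flow on $M$. It acts on graphs by $g\mapsto f\psi_tf^{-1}g\psi_t^{-1}$, which is an isometry fixing $f$.

In both cases, move $B$ by this flow. By the Hamilton--Jacobi equation, for a suitable direction of time we obtain $B_t=A_{G_t}$ with $G_t=G-tK|_B+O(t^2)$. For small $t>0$, the maximum of $G_t-F$ decreases by $t+o(t)$, while its minimum decreases by at most $o(t)$. Hence $d(A,B_t)<d(A,B)$, and
\[d(C,B)=d(C,B_t)\le d(C,A)+d(A,B_t)<d(C,B),\]
a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Prolegomena}

Let $\Phi\colon\cL\to\cL'$ be an isometry between two spaces of type (H), or two spaces of type (E). Primes on $N$ and $L$ refer to the target. Fix integers $j\ge\dim L'+2$ and $r>2j$.

\begin{dfn}
An element of $\cL$ is \textbf{tame} if it has a neighbourhood that $\Phi$ maps into a $C^r$-bounded subset of a chart of $\cL'$.
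\end{dfn}

\begin{prop}\label{prop:tame}
The tame elements form an open dense subset of $\cL$.
\end{prop}

Near a tame element, choose any chart of $\cL$ containing it, and a chart of $\cL'$ as in the definition. We can then regard $\Phi(F)$ as a function on $L'$ modulo constants. What follows holds for each choice of charts.

\begin{prop}\label{prop:lin}
Every tame element has a convex open neighbourhood $\cV$ with the following properties. There are a sign $\sigma$ and surjective $C^j$ maps $\pi_F\colon L'\to L$, depending on $F\in\cV$ continuously in the $C^1$ topology, such that:
\begin{enumerate}[label=(\roman*)]
\item If $F$ and $F+K$ lie in $\cV$, then
\[\Phi(F+K)-\Phi(F)=\sigma\int_0^1K\circ\pi_{F+tK}\,dt.\]
\item For $F\in\cV$ and every sufficiently small sharp $H$, the function $\Phi(F+H)-\Phi(F)$ has the same maximum set and the same minimum set as $\sigma H\circ\pi_F$.
\item We have $\dim L=\dim L'$. The regular points of $\pi_F$ are dense in $L'$, and each of them is the only point of its fibre.
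\end{enumerate}
\end{prop}

Here a point is \emph{regular} if the differential of $\pi_F$ is surjective there. We also view $\pi_F$ as a map from $\Phi(A_F)\subset N'$ to $A_F\subset N$. Tame elements can now be used to locate points on the image of an arbitrary element.

\begin{lemma}\label{lem:touch}
Let $F$ and $G$ lie in a common chart, with $G$ tame and $G-F$ sharp. Let $z\in A_F\cap A_G$ be the maximum point of $G-F$. If $\pi_G^{-1}(z)$ is a single point $y\in N'$, then $y\in\Phi(A_F)$.
\end{lemma}

\begin{proof}
Put $G_0=G-s(G-F)$ with $s>0$ small. Then $d(F,G)=d(F,G_0)+d(G_0,G)$, and the same holds for the images under $\Phi$. By Proposition \ref{prop:lin}(ii), $y$ is the unique maximum point or the unique minimum point of $\Phi(G)-\Phi(G_0)$. Apply Lemma \ref{lem:geodesic} in $\cL'$.
\end{proof}

We shall use the following construction twice. Let $G$ be tame, $y\in L'$ and $p=\pi_G(y)$. Choose functions $K_1,\dots,K_n$ on $L$ whose differentials at $p$ form a basis, and put $G_\xi=G+\sum\xi_iK_i$. For $(y',\xi)$ near $(y,0)\in L'\times\R^n$, define continuous maps
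\begin{equation}\label{eq:PQ}
Q(y',\xi)=\bigl(y',d\Phi(G_\xi)(y')\bigr)\in N',\qquad
P(y',\xi)=\pi_{G_\xi}\bigl(Q(y',\xi)\bigr)\in N.
\end{equation}
Here $d\Phi(G_\xi)$ is the differential of the function $\Phi(G_\xi)$ on $L'$. The $A_{G_\xi}$ are pairwise disjoint over a neighbourhood of $p$. Thus $P$ is injective as soon as the maps $\pi_{G_\xi}$ are injective on a fixed neighbourhood of $y$. It is then an open embedding, by invariance of domain.

\begin{dfn}
Let $z\in C\in\cL$. A \textbf{local model} at $(C,z)$ is an open topological embedding $\theta$ of a neighbourhood of $z$ into $N'$, for which there are neighbourhoods $O$ of $z$ and $\cO$ of $C$ such that
\[\theta(A\cap O)\subset\Phi(A)\qquad\text{for all }A\in\cO.\]
\end{dfn}

Every point $z'$ near $z$ lies on some $C'$ near $C$, and $\theta$ is also a local model at $(C',z')$.

\begin{prop}\label{prop:models}
Local models have the following properties.
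\begin{enumerate}[label=(\roman*)]
\item Let $G$ be tame, let $y\in\Phi(A_G)$ be a regular point of $\pi_G$, and put $z=\pi_G(y)$. For some $C\in\cL_z$ there is a local model $\theta$ at $(C,z)$ with $\theta(z)=y$.
\item Two local models at $(C,z)$ take the same value at $z$.
\item A local model at $(C,z)$ is a local model at $(C_1,z)$ for every $C_1$ in the connected component of $C$ in $\cL_z$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{thm:ham}}

After composing with a translation, we may assume that $\Phi(\id)=\id$. Call two points of $M\times M$, or of $M'\times M'$, \emph{aligned} if they have the same first coordinate or the same second coordinate. Distinct points of the graph of a diffeomorphism are never aligned.

\medskip\noindent\textbf{Step 1: two local models.}
Let $\theta_i$ be a local model at $(f_i,z_i)$ for $i=1,2$, and suppose that the points $z_i=(x_i,u_i)$ are not aligned. We claim that $\theta_1(z_1)$ and $\theta_2(z_2)$ are equal or not aligned.

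Choose Hamiltonian isotopies from the identity to $f_1$ and to $f_2$. They move $x_i$ to $u_i$ along a path $\gamma_i$. Since $\dim M\ge2$, a homotopy with fixed ends arranges that $\gamma_1(t)\ne\gamma_2(t)$ for all $t$. There is then a Hamiltonian isotopy $g_t$ with $g_t(x_i)=\gamma_i(t)$ for both $i$. Evaluation at $x_i$ is a fibration $\Ham(M)\to M$, so homotopy lifting shows that $g_1$ and $f_i$ lie in the same component of its fibre $\cL_{z_i}$. By Proposition \ref{prop:models}(iii), both points $\theta_i(z_i)$ lie on the graph of $\Phi(g_1)$. This proves the claim.

\medskip\noindent\textbf{Step 2: local models are products.}
Call \emph{box} an open embedding $\eta\colon U\times V\to M\times M$, with $U,V\subset M'$ open and connected, such that at each point $z$ of its image, $\eta^{-1}$ is a local model at some pair $(C,z)$. Step 1 says:
\begin{quote}
$(*)$ If $y_1\neq y_2$ are aligned points in the domains of boxes $\eta_1$ and $\eta_2$, then $\eta_1(y_1)$ and $\eta_2(y_2)$ are aligned.
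\end{quote}
By Proposition \ref{prop:models}(i), if $f$ is tame, each regular point $y$ of $\pi_f$ lies in the domain of a box with $\eta(y)=\pi_f(y)$. These points are dense in the graph of $\Phi(f)$. Proposition \ref{prop:tame} and Lemma \ref{lem:limit} then show that the domains of the boxes cover a dense subset of $M'\times M'$.

On any set of pairwise aligned points, one of the two coordinates is constant. Hence, for a box $\eta$ and $x\in U$, exactly one of the two coordinates of $\eta$ is constant on $\{x\}\times V$. Each alternative is a closed condition on $x$, so the same one holds throughout $U$. In the same way, one coordinate of $\eta$ is constant on every $U\times\{u\}$. It is the other coordinate, because $\eta$ is open. Therefore
\[\eta=\tau\circ(\alpha\times\beta),\]
where $\alpha\colon U\to M$ and $\beta\colon V\to M$ are continuous and injective, and $\tau$ is either the identity or the exchange of the two factors.

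\medskip\noindent\textbf{Step 3: gluing.}
Take two boxes, and suppose that $x\in U_1\cap U_2$. By injectivity we can choose distinct $u_1\in V_1$ and $u_2\in V_2$ with
\[\beta_1(u_1)\ne\beta_2(u_2),\qquad\beta_1(u_1)\ne\alpha_2(x),\qquad\beta_2(u_2)\ne\alpha_1(x).\]
Applied to $(x,u_1)$ and $(x,u_2)$, property $(*)$ forces $\tau_1=\tau_2$ and $\alpha_1(x)=\alpha_2(x)$. Similarly, if $V_1\cap V_2\neq\emptyset$, then $\tau_1=\tau_2$ and $\beta_1=\beta_2$ on $V_1\cap V_2$.

Given any two boxes, the domain of a third meets $U_1\times V_2$. So $\tau$ is the same for all boxes. The maps $\alpha$ glue to a continuous map on an open dense subset of $M'$, and so do the maps $\beta$.

\medskip\noindent\textbf{Step 4: conclusion.}
Let $f$ be tame and $g=\Phi(f)$. The formula
\[\tau\bigl(\pi_f(x,g(x))\bigr)=\bigl(a_f(x),b_f(g(x))\bigr)\]
defines surjective $C^j$ maps $a_f,b_f\colon M'\to M$. They agree with $\alpha$ and $\beta$ on dense sets, so they are the continuous extensions $a$ and $b$ of $\alpha$ and $\beta$, and do not depend on $f$. Let $\epsilon=1$ if $\tau$ is the identity, and $\epsilon=-1$ otherwise. For tame $f$, the map $a\times b$ sends the graph of $\Phi(f)$ into the graph of $f^\epsilon$. By Proposition \ref{prop:tame} and Lemma \ref{lem:limit}, this holds for every $f$. Taking $f=\id$ gives $a=b$, and so
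\begin{equation}\label{eq:equiv}
f^\epsilon\circ a=a\circ\Phi(f)\qquad\text{for all }f\in\Ham(M).
\end{equation}

If $a(x_1)=a(x_2)$ with $x_1\ne x_2$, then \eqref{eq:equiv} gives $a(g(x_1))=a(g(x_2))$ for every $g\in\Ham(M')$. This group is transitive on pairs of distinct points, so $a$ would be constant. Hence $a$ is bijective. It has a regular point by Proposition \ref{prop:lin}(iii), and then every point is regular by \eqref{eq:equiv}. An element that is tame for a larger value of $r$ is tame for the original one, so $a=a_f$ is of class $C^j$ for arbitrarily large $j$. Thus $a$ is a smooth diffeomorphism.

By \eqref{eq:equiv}, the form $a^*\omega$ is invariant under $\Ham(M')$. This group is transitive on symplectic frames, so $a^*\omega=c\,\omega'$ for a constant $c\ne0$. Conjugation by $a$ divides the Hofer norm by $|c|$, whence $c=\pm1$. \qed

\subsection{Proof of Theorem \ref{thm:eq}}

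\noindent\textbf{Step 1: the maps $\pi_G$ are injective.}
Let $G$ be tame. If $\pi_G(y_1)=\pi_G(y_2)$ with $y_1\ne y_2$, then $\pi_G$ restricts to a loop on each of the two arcs joining $y_1$ to $y_2$. The interior of each arc contains a regular point, which is alone in its fibre. The first loop therefore has degree $\pm1$ and is surjective. This contradicts the existence of such a point in the second arc.

\medskip\noindent\textbf{Step 2: a partially defined map.}
The stabiliser of $z$ in $\Ham(S^2)$ is connected and acts transitively on $\cL_z$, so $\cL_z$ is connected. By Proposition \ref{prop:models}, the local models therefore glue to one continuous map $\theta$ on an open subset of $S^2$. It agrees with $\pi_G^{-1}$ at the regular values of $\pi_G$, for every tame $G$.

Let $D$ be the union of the tame equators; it is open. By Step 1, near every point of $D$ the construction \eqref{eq:PQ} gives a continuous map $Q\circ P^{-1}$, which agrees with $\theta$ on a dense set. Thus $\theta$ extends continuously to $D$, and $\theta=\pi_G^{-1}$ on every tame equator $A_G$. Moreover,
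\begin{equation}\label{eq:inc}
\theta(C\cap D)\subset\Phi(C)\qquad\text{for every equator }C.
\end{equation}
Indeed, let $z\in C\cap D$. In a chart centred at $C$, approximate a small sharp function with maximum at $z$ by tame functions $G_n$. Their maximum points $z_n\in C$ converge to $z$, and $\theta(z_n)\in\Phi(C)$ by Lemma \ref{lem:touch}.

Applying the same argument to $\Phi^{-1}$ gives a map $\theta'$ on an open set $D'$. Put $W=\theta^{-1}(D')$ and $W'=\theta'^{-1}(D)$. For $z\in W$, the inclusions \eqref{eq:inc} for $\Phi$ and $\Phi^{-1}$ show that $\theta'(\theta(z))$ lies on every equator through $z$, so it equals $z$. By symmetry, $\theta\colon W\to W'$ is a homeomorphism with inverse $\theta'$.

\medskip\noindent\textbf{Step 3: extension to the sphere.}
In this step, a continuum is a compact connected set with more than one point. Recall that every non-empty open subset of a continuum contains a continuum. Separating two given points is an open condition on an equator, so every continuum meets a tame equator. Thus neither $S^2\setminus D$ nor $S^2\setminus D'$ contains a continuum.

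Suppose that $S^2\setminus W$ contains a continuum. It then contains a continuum $I\subset D$. The connected set $\theta(I)$ lies in $S^2\setminus D'$, so it is a point. Choose two disjoint continua in $I$ and two points in each. Some tame equator separates both pairs, and so meets $I$ at least twice. This contradicts the injectivity of $\theta$ on tame equators.

Hence $S^2\setminus W$ is totally disconnected, and so is $S^2\setminus W'$. The sphere is therefore the end compactification of both $W$ and $W'$, and $\theta$ extends to a homeomorphism of $S^2$. For every equator $C$ the set $C\cap W$ is dense in $C$. So \eqref{eq:inc} gives $\theta(C)\subset\Phi(C)$, and these two circles are equal. Uniqueness holds because each point is the intersection of the equators through it.

\medskip\noindent\textbf{Step 4: areas.}
The measure $m(X)=\operatorname{area}(\theta(X))$ vanishes on smooth arcs and gives mass $1/2$ to each disc bounded by an equator. Divide the sphere by meridians and parallels into $2n$ cells of equal area. Any $n$ of the cells, slightly shrunk, lie in a disc bounded by an equator, so together they have mass at most $1/2$. The same applies to the other $n$ cells. Hence any $n$ cells have total mass $1/2$, and every cell has mass $1/(2n)$. Refining the grid shows that $m$ is the area measure.

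\medskip\noindent\textbf{Step 5: a non-smooth isometry.}
Homeomorphisms that preserve smooth curves without being smooth appear in the work of Le Roux and Wolff \cite{LW}. We need one that preserves area. In Darboux polar coordinates $(\rho,\phi)$ around a point $x$, let
\[H=\chi(\rho)\,\rho^2\cos4\phi,\]
where $\chi$ is a cut-off function equal to $1$ near $0$. The time-one map $\theta$ of $H$ is an area-preserving homeomorphism, and a diffeomorphism away from $x$. Near $x$,
\[\theta(\rho,\phi)=\bigl(\rho\,g'(\phi)^{-1/2},\,g(\phi)\bigr),\]
where the circle diffeomorphism $g$ commutes with the half-turn and has exactly eight fixed points. So $\theta$ is homogeneous of degree one but not linear, and it is not differentiable at $x$.

If $\rho$ is allowed to change sign, a smooth regular curve through $x$ is the same as a smooth path $(\rho(t),\phi(t))$ with $\rho(0)=0\neq\rho'(0)$. The formula shows that $\theta^{\pm1}$ preserve this class of curves. Hence $\theta$ permutes the equators.

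Let $\theta_n$ be the time-one map of the smooth Hamiltonian $(1-\chi(n\rho))H$. Then $\theta_n\theta^{-1}$ is supported in the interior of a round disc $D_n$ about $x$ of radius $O(1/n)$. Fix an equator $A$ and put $A'=\theta(A)$. For large $n$, $A'$ misses $D_n$ or meets it in a single arc. The equator $\theta_n(A)$ agrees with $A'$ outside a compact subset of the interior of $D_n$, so $\theta_n(A)=h_n(A')$ for a Hamiltonian diffeomorphism $h_n$ supported in $D_n$. There are $k_n\in\Ham(S^2)$ that move $D_n$ off $A'$, with $\|k_n\|\to0$. Since $k_nh_nk_n^{-1}$ fixes $A'$, we get
\[d(\theta_n(A),\theta(A))\le d(h_n,k_nh_nk_n^{-1})\le2\|k_n\|\longrightarrow0.\]
Each $\theta_n$ acts on $\cE$ by an isometry, and therefore so does $\theta$. \qed

\section{Linearising an isometry}\label{sec:lin}

\subsection{Proof of Proposition \ref{prop:tame}}

Openness is clear. In a chart of $\cL'$, consider a ball $\mathcal K=\{A_F : \|F\|_{C^r}\le\varepsilon\}$, with $\varepsilon$ small. We claim that $\mathcal K$ is closed in $\cL'$ for the Hofer distance.

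Suppose that $A_{F_n}\in\mathcal K$ and $d(A_{F_n},C)\to0$. A subsequence of $F_n$ converges in $C^{r-1}$ to a function $F$. By Lemma \ref{lem:limit}, $C$ is contained in the graph of $dF$. Both are closed connected $C^1$ manifolds of the same dimension, so they are equal. The smooth manifold $C$ is thus transverse to the cotangent fibres, and $F$ is smooth. The bound on the $C^r$ norm passes to the limit, so $C\in\mathcal K$.

Countably many such balls $\mathcal K_i$ cover $\cL'$, since this space is Lindel\"of. The sets $\Phi^{-1}(\mathcal K_i)$ cover $\cL$. They are closed for the Hofer distance, hence closed. By Baire's theorem the union of their interiors is dense, and it consists of tame elements. \qed

\subsection{The extremal points of the image}

Fix a tame element and charts around it and its image. Choose a convex open neighbourhood $\cV$ of the tame element, and a convex symmetric open neighbourhood $\cN$ of $0$, such that $\cV+\cN$ lies in the first chart and is mapped to a $C^r$-bounded subset of the second. For $F\in\cV$ and $H\in\cN$, put
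\[u(H)=u_F(H)=\Phi(F+H)-\Phi(F).\]
By local flatness,
\begin{equation}\label{eq:iso}
u(0)=0,\qquad\osc\bigl(u(H)-u(K)\bigr)=\osc(H-K).
\end{equation}

Let $\cH$ be the set of sharp functions in $\cN$. Let $\cH_p$ consist of those with maximum at $p$, and $\cH_{p,q}\subset\cH_p$ of those with minimum at $q$. Each $\cH_{p,q}$ is convex. After embedding $L$ in a Euclidean space, suitable small multiples of
\[x\longmapsto\frac{|x-q|^2}{|x-p|^2+|x-q|^2}\]
give elements $H_{p,q}\in\cH_{p,q}$ that depend continuously on $p\ne q$. Since $L\setminus\{p\}$ is connected, so is $\cH_p$.

For $H\in\cH$, define $S(H)=\Max(u(H)-u(-H))$. By \eqref{eq:add} and \eqref{eq:iso},
\[S(H)=\Max u(H)\cap\Min u(-H).\]
This set is non-empty, and the condition $y\in S(H)$ is closed in $(F,H,y)$.

\begin{lemma}\label{lem:squeeze}
Let $H\in\cH_{p,q}$, $y\in S(H)$ and $y'\in S(-H)$. For all $K\in\cN$,
\[\bigl|u(K)(y)-u(K)(y')-K(p)+K(q)\bigr|\le c\,\|dK\|_{C^0}^2.\]
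The constant $c$ is independent of $F$, and uniform for $H$ in a compact subset of $\cH$.
\end{lemma}

\begin{proof}
The function $\ell(K)=u(K)(y)-u(K)(y')$ is $1$-Lipschitz for the norm $\osc$, and $\ell(\pm H)=\pm\osc H$. Therefore
\[\osc H-\osc(H-K)\le\ell(K)\le\osc(H+K)-\osc H.\]
Because $H$ is sharp, $H(x)\le H(p)-c_0\operatorname{dist}(x,p)^2$ for some $c_0>0$. It follows that $\max(H\pm K)\le H(p)\pm K(p)+\|dK\|_{C^0}^2/4c_0$. The corresponding bound for the minimum completes the proof.
\end{proof}

So far the arguments would apply to any isometric embedding. The next lemma uses the surjectivity of $\Phi$ in an essential way. Fix $F\in\cV$. We say that $H\in\cH$ is \emph{blind to} $y\in L'$ if $y\notin\Min u(H)$ and there is a neighbourhood $W$ of $y$ such that $\Max u(H')\not\subset W$ for all $H'$ near $H$.

\begin{lemma}\label{lem:blind}
For every $y\in L'$ there is $p\in L$ such that no $H\in\cH$ with an extremal point at $p$ is blind to $y$. The same holds if $\Max$ and $\Min$ are exchanged in the definition of blindness.
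\end{lemma}

\begin{proof}
Suppose that $H$ is blind to $y$. We can then choose an open neighbourhood $\mathcal W\subset\cH$ of $H$, a neighbourhood $W$ of $y$, and $\delta>0$, such that for all $H'\in\mathcal W$,
\[\Max u(H')\not\subset W\qquad\text{and}\qquad u(H')\ge\min u(H')+\delta\ \text{ on }W.\]
For any function $\beta$ supported in $W$ with $0\le\beta\le\delta$, this gives
\begin{equation}\label{eq:blind}
\osc\bigl(u(H')-\beta\bigr)=\osc u(H')=\osc H'.
\end{equation}

Assume that the first assertion fails. By compactness of $L$, there are finitely many such triples $(\mathcal W_i,W_i,\delta_i)$ for which every point of $L$ is an extremal point of a member of some $\mathcal W_i$. Choose a non-constant smooth $\beta$ supported in $\bigcap W_i$, with $0\le\beta\le\min\delta_i$, and so small that $\Phi(F)+\beta$ lies in the chart. By surjectivity, $\Phi(F)+\beta=\Phi(C)$ for some $C\in\cL$, and $C\ne A_F$.

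Equation \eqref{eq:blind} says that $d(C,F+H')=\osc H'$ for every $H'\in\mathcal W_i$. For $s<1$ close to $1$ we also have $sH'\in\mathcal W_i$, and so
\[d(C,F+H')=d(C,F+sH')+d(F+sH',F+H').\]
By Lemma \ref{lem:geodesic}, the points of $A_F$ over both extremal points of $H'$ lie on $C$. Hence $A_F\subset C$, a contradiction. For the second assertion, use $-\beta$ in place of $\beta$.
\end{proof}

\begin{lemma}\label{lem:type}
For every $F\in\cV$ and $y\in L'$ there is a unique pair $(p,\sigma)\in L\times\{\pm1\}$ such that $y\in S(\sigma H)$ for all $H\in\cH_p$.
\end{lemma}

\begin{proof}
\emph{Existence.} Take $p$ from the first assertion of Lemma \ref{lem:blind}, and let $H\in\cH_p$. If $y\notin S(H)$, then some neighbourhood of $y$ misses $S(H')$ for all $H'$ near $H$. Since $\emptyset\ne S(H')\subset\Max u(H')$ and $H$ is not blind to $y$, this forces $y\in\Min u(H)$. The same reasoning applies to $-H$. So one of the following holds:
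\[y\in S(H),\qquad y\in S(-H),\qquad y\in\Min u(H)\cap\Min u(-H).\]
These conditions are mutually exclusive and closed in $H$. As $\cH_p$ is connected, one of them holds on all of $\cH_p$. In the first two cases we are done. In the third, $y\in\Min u(H)$ for every $H\in\cH$ with an extremal point at $p$.

Now repeat the argument with the second assertion of Lemma \ref{lem:blind}. Either we are done, or there is $p'$ such that $y\in\Max u(H)$ for every $H\in\cH$ with an extremal point at $p'$. Some $H\in\cH$ has both $p$ and $p'$ among its extremal points. If both exceptional cases occurred, $u(H)$ would be constant, contrary to \eqref{eq:iso}.

\emph{Uniqueness.} Suppose that $(p,\sigma)\ne(p',\sigma')$ both have the property. Choose distinct points $q,q'\notin\{p,p'\}$, and points $y_1\in S(-\sigma H_{p,q})$ and $y_2\in S(-\sigma'H_{p',q'})$. Apply Lemma \ref{lem:squeeze} to the pairs $(y,y_1)$ and $(y,y_2)$ with the function $tK$, subtract, divide by $t$ and let $t\to0$. By \eqref{eq:iso}, we obtain
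\[\bigl|\sigma(K(p)-K(q))-\sigma'(K(p')-K(q'))\bigr|\le\osc K\]
for every smooth $K$. There is a function $K\colon L\to[-1,1]$ with $K(p)=\sigma$, $K(q)=-\sigma$, $K(p')=-\sigma'$ and $K(q')=\sigma'$; these conditions are compatible when $p=p'$, since then $\sigma'=-\sigma$. For this $K$ the inequality reads $4\le2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}

The map $(F,y)\mapsto(p,\sigma)$ of Lemma \ref{lem:type} has closed graph, because every element of $\cH_p$ is a limit of elements of $\cH_{p_n}$ when $p_n\to p$. Its target is compact, so it is continuous. In particular $\sigma$ is constant. We set $\pi_F(y)=p$.

\medskip\noindent\textbf{A quadratic estimate.}
The map $\pi_F$ is not constant, since $S(\sigma H)\neq L'$. If $\pi_F(y)=p$ and $\pi_F(y')=q\ne p$, then $y\in S(\sigma H_{p,q})$ and $y'\in S(-\sigma H_{p,q})$, so Lemma \ref{lem:squeeze} applies to this pair. Fix $y_1,y_2$ with distinct images $p_1,p_2$. Every point of $L$ is at distance at least $\frac12\operatorname{dist}(p_1,p_2)$ from one of $p_1,p_2$. Comparing each $y$ with $y_1$ or $y_2$, and $y_1$ with $y_2$, we find
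\begin{equation}\label{eq:quad}
\osc\bigl(u_F(K)-\sigma K\circ\pi_F\bigr)\le c\,\|dK\|_{C^0}^2\qquad\text{for all }K\in\cN.
\end{equation}
Together with \eqref{eq:iso}, this gives $\osc(K\circ\pi_F)=\osc K$ for every smooth $K$. Hence $\pi_F$ is surjective. We may therefore choose $p_1,p_2$, and with them the constant $c$, independently of $F$. Integrating \eqref{eq:quad} along a segment proves (i).

\medskip\noindent\textbf{Regularity.}
Fix $K\in\cN$ and put $v_t=u_F(tK)/t$ for $0<t\le1$. By \eqref{eq:quad} and tameness,
\[\|v_t-v_{t/2}\|_{C^0}\le c\,t,\qquad\|v_t-v_{t/2}\|_{C^r}\le c/t.\]
The interpolation inequality $\|v\|_{C^j}\le c\,\|v\|_{C^0}^{1-j/r}\|v\|_{C^r}^{j/r}$ yields
\[\|v_t-v_{t/2}\|_{C^j}\le c\,t^{1-2j/r}.\]
Since $r>2j$, these bounds are summable over $t=2^{-n}$. The limit of the $v_t$, which is $\sigma K\circ\pi_F$, is therefore of class $C^j$, with a bound independent of $F$. Taking for $K$ small multiples of the coordinates of an embedding of $L$, we see that the maps $\pi_F$ are uniformly bounded in $C^j$. They depend continuously on $F$ in $C^0$, and hence in $C^1$.

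\medskip\noindent\textbf{Proof of (ii).}
Let $H\in\cH_{p,q}$. By definition of $\pi_F$,
\[\pi_F^{-1}(p)\subset S(\sigma H)\subset\Max u(\sigma H),\qquad
\pi_F^{-1}(q)\subset S(-\sigma H)\subset\Min u(\sigma H).\]
Conversely, \eqref{eq:add} and \eqref{eq:iso} give $\Max u(\sigma H)\subset\Max u(t\sigma H)$ for $0<t<1$. As $t\to0$, the functions $u(t\sigma H)/t$ converge uniformly to $H\circ\pi_F$. Hence $\Max u(\sigma H)\subset\pi_F^{-1}(p)$. The minimum set is treated in the same way. This proves (ii) for all functions in $\cH$.

\medskip\noindent\textbf{Proof of (iii).}
We first show that
\begin{equation}\label{eq:irred}
\pi_F(L'\setminus W)\ne L\qquad\text{for every non-empty open set }W\subset L'.
\end{equation}
Suppose that this fails for $W$, and let $y\in W$. Given any $p\in L$, choose $q\notin\{p,\pi_F(y)\}$ and put $H=\sigma H_{p,q}$. By (ii), $y\notin\Min u(H)$. Also by (ii), for $H'$ near $H$ the set $\Max u(H')$ is a fibre of $\pi_F$, so it is not contained in $W$. Thus $H$ is blind to $y$. Since $p$ was arbitrary, this contradicts Lemma \ref{lem:blind}.

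By Sard's theorem, which applies by our choice of $j$, the regular values of $\pi_F$ are dense. If a non-empty open set $W$ contained no regular point, the compact set $\pi_F(L'\setminus W)$ would contain all regular values, contradicting \eqref{eq:irred}. So regular points are dense.

Finally, let $y$ be regular and suppose that $\pi_F(y_1)=\pi_F(y)$ with $y_1\ne y$. The map $\pi_F$ is open near $y$. Hence there are disjoint neighbourhoods $W_1$ of $y_1$ and $W$ of $y$ with $\pi_F(W_1)\subset\pi_F(W)$, and $W_1$ contradicts \eqref{eq:irred}. So a regular point is alone in its fibre, which also forces $\dim L'=\dim L$. \qed

\section{Local models and their propagation}\label{sec:models}

We now prove Proposition \ref{prop:models}.

\subsection{Existence and uniqueness}

\begin{lemma}\label{lem:exist}
Let $F$ and $G$ lie in a common chart, with $G$ tame and $G-F$ sharp. Suppose that the maximum point $z$ of $G-F$ is the image under $\pi_G$ of a regular point $y$. Then there is a local model $\theta$ at $(A_F,z)$ with $\theta(z)=y$.
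\end{lemma}

\begin{proof}
Consider the maps $P$ and $Q$ of \eqref{eq:PQ}. For $(y',\xi)$ near $(y,0)$, the point $y'$ is regular for $\pi_{G_\xi}$, and so it is alone in its fibre. Hence $P$ is an open embedding. By Proposition \ref{prop:lin}(i),
\[d\Phi(G_{\xi'})(y')-d\Phi(G_\xi)(y')
=\sigma\sum_i(\xi'_i-\xi_i)\int_0^1d\bigl(K_i\circ\pi_{G_{\xi+t(\xi'-\xi)}}\bigr)(y')\,dt.\]
The $n$ integrals are close to the basis $d(K_i\circ\pi_G)(y)$, so they are linearly independent. Thus $Q$ is injective near $(y,0)$, and is also an open embedding. Put $\theta=Q\circ P^{-1}$.

Let $F'$ be close to $F$, and let $z'=P(y',\xi)$ be a point of $A_{F'}$ close to $z$. Then $G_\xi-F'$ is sharp and has a critical point at $z'$. By non-degeneracy of the maximum of $G-F$, this is its maximum point. Lemma \ref{lem:touch} gives $\theta(z')\in\Phi(A_{F'})$.
\end{proof}

Part (i) of the proposition follows on taking $F=G-H$, with $H$ small, sharp and maximal at $z$.

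For (ii), let $\theta$ be a local model, with open neighbourhoods $O$ and $\cO$ as in the definition, and let $B=A_G\in\cO$ be tame. We claim that
\begin{equation}\label{eq:inverse}
\pi_G(\theta(z'))=z'\qquad\text{for all }z'\in B\cap O.
\end{equation}
By invariance of domain, $\theta$ embeds $B\cap O$ as an open subset of $\Phi(B)$. So by continuity it suffices to consider the case where $y=\theta(z')$ is regular. If $\pi_G(y)\ne z'$, choose $K$ with $dK=0$ at $z'$ and $dK\ne0$ at $\pi_G(y)$. For small $t$, the point $z'$ lies on $A_{G+tK}$, and hence $y$ lies on $\Phi(A_{G+tK})$. In other words, $d\Phi(G+tK)(y)$ does not depend on $t$. By Proposition \ref{prop:lin}(i), its derivative at $t=0$ is $\sigma\,d(K\circ\pi_G)(y)$, which is non-zero. This contradiction proves \eqref{eq:inverse}.

A regular value of $\pi_G$ has exactly one preimage. So two local models at $(C,z)$ agree at all regular values of $\pi_G$ near $z$, for every tame $A_G$ near $C$. Such points accumulate at $z$, and (ii) follows.

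\subsection{Propagation}

To prove (iii), it suffices to find, for every $C\in\cL_z$, a neighbourhood $\cO$ of $C$ with the following property: a local model at $(C_0,z)$ for one $C_0\in\cO\cap\cL_z$ is a local model at $(C_1,z)$ for all $C_1\in\cO\cap\cL_z$. Indeed, the set of elements of $\cL_z$ at which a given map is a local model is then open and closed.

Work in a chart centred at $C$, and fix a small sharp function $H$ with maximum at $z$. Choose open neighbourhoods $\cO$ of $0$, $\mathcal B$ of $H$, and $U\subset L$ of $z$, such that for all $F\in\cO$ and $G\in\mathcal B$, the function $G-F$ is sharp and its maximum point is its only critical point in $U$.

Let $\theta$ be a local model at $(C_0,z)$, with $C_0\in\cO$. Take open neighbourhoods $\cO_0\subset\cO$ of $C_0$ and $O$ of $z$ as in the definition. Shrink $O$ so that it lies over $U$, and so that each of its points lies on a member of $\cO_0$ and on a member of $\mathcal B$. We show that
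\begin{equation}\label{eq:prop}
\theta(A_F\cap O)\subset\Phi(A_F)\qquad\text{for all }F\in\cO.
\end{equation}

First let $G\in\mathcal B$ be tame, and let $y$ be a regular point of $\pi_G$ with $z'=\pi_G(y)\in O$. Choose $F'\in\cO_0$ with $z'\in A_{F'}$. Then $z'$ is the maximum point of $G-F'$. Lemma \ref{lem:exist} gives a local model at $(A_{F'},z')$ with value $y$ at $z'$. Since $\theta$ is a local model at the same pair, part (ii) gives $y=\theta(\pi_G(y))$. Regular points are dense, so this identity holds for every $y\in\pi_G^{-1}(O)$. As $\pi_G$ is surjective, we conclude that
\[\pi_G^{-1}(z')=\{\theta(z')\}\qquad\text{for all }z'\in A_G\cap O.\]

Now let $F\in\cO$ and $z'\in A_F\cap O$. Choose $G\in\mathcal B$ with $z'\in A_G$, and tame elements $G_n\to G$. The maximum points $z_n\in A_F\cap A_{G_n}$ of $G_n-F$ converge to $z'$. For large $n$ the fibre of $\pi_{G_n}$ over $z_n$ is $\{\theta(z_n)\}$, so $\theta(z_n)\in\Phi(A_F)$ by Lemma \ref{lem:touch}. Passing to the limit gives \eqref{eq:prop}, and completes the proof of Proposition \ref{prop:models}. \qed

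\section{Some consequences and discussions}\label{sec:consequences}

Let $\Symp^\pm(M,\omega)$ be the group of diffeomorphisms that preserve $\omega$ up to sign.

\begin{coro}
The left and right translations generate a normal subgroup of the isometry group of $\Ham(M,\omega)$. The quotient is isomorphic to
\[\bigl(\Symp^\pm(M,\omega)/\Ham(M,\omega)\bigr)\times\Z/2.\]
For the two-sphere it has order four, and is generated by the inversion and by conjugation with a reflection.
\end{coro}

\begin{proof}
By Theorem \ref{thm:ham}, the isometries that fix the identity are the maps $f\mapsto a^{-1}f^\epsilon a$. The pair $(a,\epsilon)$ is unique, because $\Ham(M)$ is non-abelian and only the identity commutes with all its elements. These maps normalise the group generated by the translations, and belong to it exactly when $\epsilon=1$ and $a\in\Ham(M)$. On the sphere, every symplectomorphism is Hamiltonian.
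\end{proof}

Theorem \ref{thm:ham} also shows that an isometry fixing the identity commutes with taking powers, preserves topological entropy, and preserves the set of autonomous diffeomorphisms. On the sphere, it permutes the stabilisers of equators. All these objects can thus be recovered from the distances and the position of the identity.

\begin{rk}
In the proof of Theorem \ref{thm:ham} we used only that the two metrics are bi-invariant and satisfy the formula of Proposition \ref{prop:flat}. The equality $|c|=1$ in the last step can be checked inside a chart. The conclusion therefore holds for an isometry between any two bi-invariant metrics that agree with Hofer's metric on a $C^2$-neighbourhood of the identity.
\end{rk}

Theorem \ref{thm:eq} does not say exactly which homeomorphisms occur.

\begin{ques}
Does every area-preserving homeomorphism of $S^2$ that permutes the smooth equators act on $\cE$ by an isometry?
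\end{ques}

Finally, Baire's theorem enters our proof through the smoothness of the elements of $\cL'$, so the argument does not apply to metric completions.

\begin{ques}
What are the isometries of the Hofer completion of $\Ham(M,\omega)$?
\end{ques}

\section{Annex}

We prove Proposition \ref{prop:flat} for equators. The statement is an analogue of a theorem of Milinkovi\'c for cotangent bundles \cite{Mi}. The only additional point is to deal with Hamiltonian paths that return the equator to itself.

Let $L_0$ be the round equator, and let $\chi$ be a cut-off function of the fibre coordinate, equal to $1$ near $L_0$. For small $F$ of mean zero, put $\widetilde F=\pm\chi F$, with the sign chosen so that its time-one map sends $A_G$ to $A_{F+G}$ for all small $G$. By invariance it suffices to show that $d(L_0,A_F)=\osc F$. The inequality $\le$ holds because $\osc\widetilde F=\osc F$.

Let $c$ be the Lagrangian spectral invariant of $L_0$ associated with the fundamental class \cite{LZ}, which is the link spectral invariant of \cite{CGHMSS} for one component. Write $\overline H$ and $H\#K$ for the Hamiltonians that generate the inverse and the composed flows, and put $\gamma(H)=c(H)+c(\overline H)$. We use the following standard properties.
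\begin{itemize}
\item $0\le\gamma(H)\le\int_0^1\osc H_t\,dt$, and $\gamma(H\#K)\le\gamma(H)+\gamma(K)$.
\item $c(H)$ is the action of a capped chord of $H$ with ends on $L_0$.
\item $c(\pm\widetilde F)=\max_{L_0}(\pm\widetilde F)$ for small $F$, so that $\gamma(\widetilde F)=\osc F$.
\end{itemize}
If the time-one map of $K$ preserves $L_0$, its chords form a connected family. Their actions then form one coset $\kappa+\frac12\Z$, and those of $\overline K$ form $-\kappa+\frac12\Z$. Hence $\gamma(K)\in\frac12\Z$.

Now let $H$ be any Hamiltonian whose time-one map sends $L_0$ to $A_F$, and write $H=\widetilde F\#K$. The time-one map of $K$ preserves $L_0$. If $\gamma(K)=0$, then $\gamma(H)\ge\gamma(\widetilde F)-\gamma(K)=\osc F$. Otherwise $\gamma(H)\ge\frac12-\osc F$, which exceeds $\osc F$ for small $F$. In both cases $\int_0^1\osc H_t\,dt\ge\osc F$. \qed

\end{document}
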